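# Ancient Ricci flows asymptotic to a neck: classification without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ancient Ricci flow of dimension $n\ge4$ with tangent flow at infinity $\mathbb R\times S^{n-1}$ is the shrinking cylinder, the Bryant soliton or Perelman's oval. We assume no curvature sign and no self-similarity, and the flow may a priori be singular. This gives canonical neighborhoods near neck singularities in all dimensions.

## 1. Results

Throughout, $n\ge4$. A *smooth flow* is a Ricci flow on a connected $n$-manifold with complete time slices and bounded curvature on compact time intervals. A *limit flow* is a noncollapsed $\mathbb F$-limit of smooth flows [B2, B3]. Limit flows may be singular, and they include smooth flows. A *neck flow* is an ancient limit flow $\mathcal X$, defined over $(-\infty,T)$, whose tangent flow at infinity is $\mathbb R\times S^{n-1}$. Equivalently, its regular part is asymptotically $(n,1)$-cylindrical [BL, Corollary 6.37, Lemma 6.38].

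The best previous results are the following.

* Bamler and Lai [BL, Theorems 1.1, 1.3, 1.4] showed that a flow asymptotic to $\mathbb R^k\times S^{n-k}$ is a cylinder, has a dominant linear mode, or has a dominant quadratic mode. In the linear case it is exponentially asymptotic to $\mathbb R^{k-1}\times\mathrm{Bryant}$, and it is isometric to this model if $\mathrm{Rm}\ge0$. In the quadratic case they obtain asymptotic expansions.
* Chan and Lai [CL] showed that a smooth *steady gradient soliton* asymptotic to $\mathbb R\times S^{n-1}$ is the Bryant soliton.
* Brendle–Naff [BN], Brendle–Daskalopoulos–Naff–Šešum [BDNS] and Hebbar [He] classified smooth neck flows *with $\mathrm{Rm}\ge0$*.

For $k=1$ we remove these hypotheses and turn the Bamler–Lai alternative into a classification.

**Theorem A.** *Every neck flow is smooth. Up to scaling, time translation and restriction of the time interval, it is the shrinking cylinder, the Bryant soliton (dominant linear mode), or Perelman's ancient oval (dominant quadratic mode).*

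**Theorem B.** *For every $\eta>0$ there is $\delta=\delta(n,\eta)>0$ with the following property. Let $(M,g_t)_{t\in[-1,0]}$ be a smooth flow. Suppose that an $H_n$-center of $(x,0)$ at time $-1$ is the center of a $\delta$-neck at scale $1$. Then $R(x,0)>0$, and $(M,R(x,0)g_0,x)$ is $\eta$-close in the pointed smooth topology to a rescaled time slice of the cylinder, the Bryant soliton, Perelman's oval or the round sphere.*

After rescaling, the hypothesis of Theorem B holds at every point of a spacetime neighborhood of a singularity with tangent flow $\mathbb R\times S^{n-1}$. Theorems A and B are Ricci flow counterparts of the theorems of Choi–Haslhofer–Hershkovits–White [CHHW] for mean curvature flow.

For $k\ge2$ we weaken the curvature hypothesis of [BL, Theorem 1.4], but we do not remove it.

**Theorem C.** *A smooth ancient flow asymptotic to $\mathbb R^k\times S^{n-k}$, with dominant linear mode and $\mathrm{Ric}\ge0$, is $\mathbb R^{k-1}\times\mathrm{Bryant}$ up to scaling.*

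**Method.** In the linear case we first raise the Bamler–Lai decay rate above $1/2$. A renormalized Perelman functional (compare [Ha]) then produces very early time slices that are solitons up to a small $L^2$ error. We prove that such slices are rigid, with no curvature bound on their caps. This step adapts the scalar curvature comparison and positive mass argument of [CL], replacing their maximum principle by a divergence identity in the spirit of [Br]. In the quadratic case we show that necks have $\mathrm{Rm}\ge0$ and that caps blow up to the linear case. This is why singular flows must be allowed.

## 2. Tools

We write $\Box=\partial_t-\Delta$. A $\delta$-neck at scale $r$ is a region that, after rescaling by $r^{-2}$, is $\delta$-close to $dx^2+g_S$, where $\mathrm{Ric}_{g_S}=\frac12g_S$ [BL, Definition 2.6].

**Heat kernels** [B1]. Let $\nu_{x,t;s}$ denote the conjugate heat kernel measures.

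**(H1)** The $W_1$-distance between two such measures is nondecreasing in $s$. There is a point $z$, called an $H_n$-center, with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le H_n(t-s)$. Also $\int R\,d\nu_{x,t;s}\le \frac n{2(t-s)}$.

**(H2)** If $|\mathrm{Rm}|\le K/(1+\tau)$ on $B_{t-\tau}(p,K^{-1}\sqrt{1+\tau})$ for $0\le\tau\le\tau_1$, then $\int d_{t-\tau}(p,\cdot)\,d\nu_{p,t;t-\tau}\le C(K)\sqrt{1+\tau}$ for these $\tau$. This is [B1, Proposition 9.5] applied on dyadic intervals.

**Limit flows** ([B2], [B3, §2], and [B4, Appendix A] for noncompact flows).

**(L1)** Convergence is smooth on the regular part $\mathcal R$. Each $\mathcal R_t$ is connected, with metric completion $\mathcal X_t$. Limit flows with a uniform Nash entropy bound subconverge to a limit flow, and the entropies converge. A volume lower bound at an $H_n$-center gives such an entropy bound. On an ancient flow, $\mathcal N_\infty=\lim_{\tau\to\infty}\mathcal N_x(\tau)$ is independent of $x$ and bounds all Nash entropies from below. For a neck flow, Stirling's formula gives
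$$e^{\mathcal N_\infty}=\Big(\frac{n-2}{2\pi e}\Big)^{\frac{n-1}2}|S^{n-1}|\ \ge\ \sqrt{2/e}\;e^{-\frac1{6(n-2)}}>\tfrac12 .$$

**(L2)** Tangent flows are limit flows, and they are Euclidean exactly at regular points. A tangent flow with Ricci-flat regular part is the static flow on a metric cone, with singular set of codimension at least $4$. If its regular part carries $j$ time-independent functions with parallel orthonormal gradients, it splits off $\mathbb R^j$ [B3, Theorems 2.6, 2.16, 2.18 and §15].

**(L3)** Suppose limit flows converge smoothly at one time to a complete manifold of bounded geometry. Then at later times they converge smoothly to the smooth flow starting there, as long as all these flows exist. This follows from pseudolocality [P] and uniqueness [CZ]. In particular, a limit flow with such a time slice agrees from then on with the smooth flow.

**The Bryant soliton.** Write $g_B=dy^2+\varphi(y)^2g_{S^{n-1}(1)}$, with potential $\rho$ normalized by
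$$\mathrm{Ric}=\nabla^2\rho,\qquad R+|\nabla\rho|^2=1,\qquad \min\rho=0.$$
It has $\mathrm{Rm}>0$. At infinity, $\rho\sim y$, $\varphi^2\asymp\rho$, $R\asymp\rho^{-1}$ and $\mathrm{Rm}\ge c\rho^{-2}$. Along its Ricci flow, $\partial_t\rho=-|\nabla\rho|^2$. Hence $\Box\rho=-1$ and
$$\Box e^{-c\rho}\ge c(1-c)e^{-c\rho}.\tag{1}$$

Put $w=|\nabla\rho|^2=P(\rho)$, and let $\sigma=P^{-1}:[0,1)\to[0,\infty)$. Let $\mu(w)$ and $\lambda(w)$ be the radial and spherical Ricci eigenvalues. These functions and $\beta=(\mu-\lambda)/w$ are smooth on $[0,1)$, and [CL, §2]
$$\sigma'=\frac1{2\mu},\qquad \mu+(n-1)\lambda=1-w,\qquad \mu+2w\mu\mu'=\mu^2+(n-1)\lambda^2.\tag{2}$$
By (2), $(\lambda-\mu)'$ equals $\frac{n-2}{(n+2)(n-1)}$ at $w=0$, and it would equal $\frac{n-2}{2(n-1)}$ at any other zero of $\lambda-\mu$. So $\lambda>\mu$ for $w>0$. Using (2) again,
$$\alpha:=1-2\beta+2\mu'=\frac{(\lambda-\mu)\big((n-1)\lambda+2\mu\big)}{w\mu}>0 .\tag{3}$$

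Let $c_n=\frac{4(n-1)}{n-2}$. By [CL, Lemmas 5.1, 5.2] there is a smooth $v\ge1$ on $[0,\infty)$ such that $v(\rho)^{4/(n-2)}g_B$ is Euclidean and
$$c_nv''-c_nv'+v>0,\qquad P\,(c_nv''-c_nv'+v)=v-c_nv'.\tag{4}$$
The Euclidean radius $\varrho=\varphi v^{2/(n-2)}$ satisfies $\log\varrho\asymp\sqrt\rho$. Thus $v\to\infty$, while $v$ and its derivatives are $O(e^{C\sqrt\rho})$.

**Results of Bamler–Lai.**

**(BL1)** [BL, Theorem 7.1, Corollary 7.3] Suppose $\mathcal X$ is asymptotic to $\mathbb R^k\times S^{n-k}$ and has dominant linear mode. Let $g_B$ also denote the flow $\mathbb R^{k-1}\times\mathrm{Bryant}$. After scaling, a region $\{\rho>A_0,\ t<T\}$ embeds in $\mathcal R$, preserving time and worldlines, with $|\nabla^m(g-g_B)|\le C_me^{-c_m\rho}$ for some $c_m>0$. If the slices $\mathcal R_t$ are complete and $\mathrm{Rm}\ge0$, the flow is the model.

**(BL2)** [BL, Propositions 8.16, 8.23] A neck flow has an invariant $\mathsf Q\ge0$. It is unchanged by time shifts, scales like a length, and is continuous when neck flows converge to a neck flow. It vanishes exactly for the cylinder and for flows with dominant linear mode.

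**(BL3)** [BL, Theorem 6.34] For each $\delta$ there is $\varepsilon$ with the following property. Let $p_\pm$ be centers of $\varepsilon$-necks at times $t_-<t_+<t_0$ and scales $\sqrt{t_0-t_\pm}$, with $p_-$ an $H_n$-center of $p_+$. Then on $[t_-,t_+]$ the worldline of $p_+$ exists and consists of centers of $\delta$-necks at scale $\sqrt{t_0-t}$.

**(BL4)** If $\delta$ is small, an ancient limit flow with such a worldline on $(-\infty,t_+]$ is a neck flow. This follows from (H2) and [BL, Corollary 6.33], applied to the blow-downs.

Finally, we use the **positive mass theorem**: a complete asymptotically flat manifold with $R\ge0$ has nonnegative mass. It is due to Schoen–Yau for $n\le7$; see [BW, KWW] for all $n$.

## 3. The decay rate

**Proposition 1.** *In (BL1), for every $k$, one can take $c_m=c$ for any $c<1$.*

*Proof.* Here $O(\cdot)$ includes all derivatives, and all operators refer to $g_B$. By interpolation, $g-g_B=O(e^{-c\rho})$ for some $c\in(0,1)$. It suffices to improve $c$ to any $c'<\min(2c,1)$.

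Cut off $g-g_B$ near $\{\rho=A_0\}$ to get a tensor $\kappa$ on the whole model. Linearizing the Ricci flow gives
$$\partial_t\kappa=\Delta_L\kappa-\mathcal L_Wg_B+O(e^{-2c\rho}),\qquad W=\operatorname{div}\kappa-\tfrac12\nabla\operatorname{tr}\kappa .$$
Solve $\partial_t\xi=\Delta\xi+\mathrm{Ric}(\xi)+W$ with zero data at times tending to $-\infty$. Since $\Box|\xi|\le|W|$, the barrier (1) and interior estimates give an ancient solution $\xi=O(e^{-c\rho})$. The tensor $\tilde\kappa=\kappa+\mathcal L_\xi g_B$ satisfies
$$(\partial_t-\Delta_L)\tilde\kappa=O(e^{-2c\rho}),\qquad \partial_t\xi=\operatorname{div}\tilde\kappa-\tfrac12\nabla\operatorname{tr}\tilde\kappa .$$
In particular, $\Box|\tilde\kappa|\le C\rho^{-1}|\tilde\kappa|+Ce^{-2c\rho}$.

Take $A'$ large and then $K$ large. By (1), for every $\epsilon>0$ the function
$$Ke^{-c'\rho}+\epsilon e^{-c\rho-c(1-c)t/2}$$
is a supersolution on $\{\rho\ge A'\}$. It dominates $|\tilde\kappa|$ on $\{\rho=A'\}$ and at very negative times. Applying the maximum principle and letting $\epsilon\to0$ gives $\tilde\kappa=O(e^{-c'\rho})$.

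Hence $\partial_t|\xi|\le|\partial_t\xi|\le Ce^{-c'\rho}$, where we used $\mathrm{Ric}\ge0$. Along backward worldlines in $\{\rho\ge A'\}$, $\rho$ grows at a definite rate. Integration from $-\infty$ therefore gives $|\xi|\le Ce^{-c'\rho}$. By interpolation, $\kappa=\tilde\kappa-\mathcal L_\xi g_B$ decays at every rate below $c'$. ∎

From here until Section 8 we take $k=1$.

## 4. Rigidity of almost solitons

Consider connected manifolds $N_j=K_j\cup\mathcal E$, where $K_j$ is compact and $\mathcal E=\{\rho>A\}$ is a fixed Bryant end. They carry metrics $g_j$ and functions $f_j$; we often omit $j$. Put $h=\mathrm{Ric}-\nabla^2f$. Assume, with constants independent of $j$:

1. $\mathrm{Vol}(K_j)\le C$, and on $K_j$ we have $R\ge C^{-1}$ and $f\le C$.
2. On $\mathcal E$ we have $g\ge C^{-1}g_B$ and $R\ge(C\rho)^{-1}$. Moreover, $g-g_B$ and $f-\rho$ are $O(e^{-3\rho/4})$ with all derivatives.
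3. $R+1=2\Delta f+|\nabla f|^2$.
4. $\int_{N_j}|h|^2e^f\to0$.

**Proposition 2.** *Every smooth subsequential limit of $g_j|_{\mathcal E}$ is locally isometric to the Bryant soliton where $\rho$ is large.*

*Proof.* Put $w=|\nabla f|^2$ and $\gamma=\operatorname{tr}h$. Assumption 3 gives
$$\Delta f=1-w+\gamma,\qquad R=1-w+2\gamma.\tag{5}$$

**Step 1: a divergence identity.** Where $w<1$, define
$$E=\nabla^2f-\lambda(w)g-\beta(w)\,df\otimes df,\qquad Z=\tfrac12\nabla w-(\mu(w)+\gamma)\nabla f .$$
Then $\operatorname{tr}E=\gamma$ and $E(\nabla f)=\frac12\nabla w-\mu\nabla f$. Bochner's formula and (5) give
$$\operatorname{div}Z=|\nabla^2f|^2-(\tfrac12+\mu')\langle\nabla f,\nabla w\rangle+h(\nabla f,\nabla f)-(\mu+\gamma)\Delta f.\tag{6}$$
Substitute
$$|\nabla^2f|^2=\mu^2+(n-1)\lambda^2+2\lambda\gamma+2\beta E(\nabla f,\nabla f)+|E|^2,\qquad \tfrac12\langle\nabla f,\nabla w\rangle=E(\nabla f,\nabla f)+\mu w .$$
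The terms free of $E$ and $h$ cancel by (2), leaving
$$\operatorname{div}Z=|E|^2-\alpha E(\nabla f,\nabla f)+O(|h|+|h|^2).\tag{7}$$
If $m(w)>0$ solves $m'=\alpha m/(2\mu)$, then
$$\operatorname{div}(mZ)=m|E|^2+\frac{\alpha m}\mu|E(\nabla f)|^2+O\big(|h|(1+|h|+|E|)\big).\tag{8}$$
The errors are uniform when $w$ is bounded away from $1$.

**Step 2: comparison in measure.** Fix a large $L$, and let $\Omega=N_j\setminus\{\rho>L\}$ and $\eta=e^{-L/2}$. In this step constants may depend on $L$. We claim that for every $s$,
$$\mathrm{Vol}\big(\Omega\cap\{f>-s\}\setminus\{w<1,\ \sigma(w)\le f+2\eta\}\big)\to0.\tag{9}$$

Choose $c_0>0$ with $R\ge c_0$ on $\Omega$ and $w\le1-c_0$ on $\partial\Omega$. Put $w_1=1-c_0/2$. By (5),
$$1+w\le C|h|\quad\text{on }\Omega\cap\{w\ge w_1\}.\tag{10}$$
Modify $\mu$ and $m$ on $[w_1,\infty)$ so that both are smooth, positive and constant on $[1,\infty)$, with $m'\ge0$. Extend $\sigma$ by $\sigma'=1/(2\mu)$, and put $G=\sigma(w)-f$. Then $Z=\mu\nabla G-\gamma\nabla f$ is defined on all of $\Omega$. By assumption 2, $G<\eta$ on $\partial\Omega$.

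On $\{w\ge w_1\}$ redefine $E=\nabla^2f$. Using (6) and (10) on that set, and (3) and (8) on its complement, we have everywhere on $\Omega$
$$\operatorname{div}(mZ)\ge c|E|^2-C(|h|+|h|^2),\qquad|\langle Z,\nabla f\rangle|\le C(|E|+|h|)(1+|h|).$$

Let $\Phi(G)$ increase linearly from $0$ at $G=\eta$ to $1$ at $G=2\eta$. For $s\ge1$, let $\zeta(f)$ increase linearly from $0$ at $f=-2s$ to $1$ at $f=-s$. Both functions are constant elsewhere. Integrate $\operatorname{div}(\Phi\zeta^2mZ)$ over $\Omega$; there is no boundary term. Since $f\le C$, $w$ is bounded where $\Phi'\ne0$. Young's inequality gives
$$\int_\Omega\zeta^2\big(\Phi|E|^2+\Phi'|\nabla G|^2\big)\le C\int_\Omega\zeta'^2(1+|h|)^2+C\int_\Omega\zeta^2(|h|+|h|^2)\le\frac C{s^2}+o(1).$$
Here $C$ is independent of $s$, and we used assumption 4 on $\{f\ge-2s\}$. Since $R=\Delta f+\gamma$ and $\zeta'\ge0$,
$$c_0\int_\Omega\Phi\zeta^2\le\int_\Omega\Phi\zeta^2(\Delta f+\gamma)\le-\int_\Omega\Phi'\zeta^2\langle\nabla G,\nabla f\rangle+o(1)\le\frac Cs+o(1).$$
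Thus $\limsup_j\mathrm{Vol}(\Omega\cap\{G\ge2\eta,\ f>-s\})\le C/s$. The left side is nondecreasing in $s$, so it vanishes. Together with (10), this proves (9).

**Step 3: the conformal metric.** Extend $v$ to a smooth positive function on $\mathbb R$ that is constant on $(-\infty,-1]$. Put
$$V=v(f),\qquad \hat g=V^{4/(n-2)}g,\qquad S=V(RV-c_n\Delta V),$$
so that $R_{\hat g}\,d\hat g=S\,dg$. By (5),
$$S/V=q(f,w)+\gamma(2v-c_nv'),\qquad q=(1-w)(v-c_nv')-c_nv''w .$$
By (4), for $f\ge0$ the function $q$ is a positive multiple of $P(f)-w$.

We claim that $\int S_-\,dg\to0$. There are four regions to consider.

* On $\{f\le-1\}$ we have $S=RV^2>0$.
* On $\{\rho>L\}$ we have $|S|\le Ce^{-\rho/2}$.
* On the set in (9) with $s=1$, we have $|S|\le C(L)(1+|h|)$, so its contribution tends to zero.
* On the rest of $\Omega$ we have $q(f+2\eta,w)\ge0$. Hence $S\ge-\eta e^{C\sqrt L}-C(L)|h|$.

Since $\mathrm{Vol}(\Omega)\le CL^n$, we get $\limsup_j\int S_-\le Ce^{-L/4}$. Letting $L\to\infty$ proves the claim.

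**Step 4: positive mass.** Fix a cutoff $\chi$ supported in $\mathcal E$ and equal to $1$ on $\{\rho\ge A+1\}$. Then
$$|(R-c_n\Delta)(\chi V)|\le Ce^{-\rho/2}\mathbf 1_{\mathcal E}\le C'R .$$
So $\chi V\pm C'$ are barriers. Solving Dirichlet problems with boundary values $V$ on an exhaustion gives $U>0$ with $c_n\Delta U=RU$ and $|U-\chi V|\le C'$. Thus $\omega=U/V$ is bounded and tends to $1$ at infinity, both uniformly in $j$.

The metric $\hat g$ differs from the Euclidean metric by terms that decay, with all derivatives, faster than any power of $\varrho$. Since $c_n\Delta_{\hat g}\omega=R_{\hat g}\omega$, we have $\omega=1+a\varrho^{2-n}+O(\varrho^{1-n})$. The metric $\omega^{4/(n-2)}\hat g$ is complete and scalar-flat, so $a\ge0$ by the positive mass theorem. Therefore
$$\int\big(c_nV^2|\nabla\omega|^2+S\omega^2\big)dg=-c_n(n-2)|S^{n-1}|\,a\le0 .$$
By Step 3, $\int_{\{\rho>A'\}}|S|\to0$ for some fixed $A'$.

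**Step 5: conclusion.** Pass to a smooth limit $(g,f)$ on $\mathcal E$. For large $\rho$ it has $h=0$ and $S=0$, hence $w=P(f)$. So $Z=E(\nabla f)=0$, and (7) gives $E=0$.

The level sets of $f$ are therefore parallel and umbilic, with the same principal curvatures as in the Bryant soliton. Thus $g=dy^2+\varphi(y)^2\bar g$. The curvature of $g$ is exponentially close to that of $g_B$, while $\varphi^2\asymp y$. Letting $y\to\infty$ in the Gauss equation shows that $\bar g$ has constant curvature $1$. ∎

## 5. The dominant linear mode

**Lemma 3.** *Let $\mathcal X$ be an ancient limit flow with $\mathcal N_\infty>-\log2$. If $|\mathrm{Rm}|$ is bounded on $\mathcal R$ over an open time interval, then $\mathcal X$ has no singular points in that interval.*

*Proof.* We use Federer's dimension reduction. By (L2), a tangent flow at a singular point is a singular static cone with flat regular part and entropy greater than $-\log2$. The same holds for the tangent flows at its own singular points. Among all these iterated tangent flows, choose one of the form $\mathbb R^j\times C'$ with $j$ maximal.

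Suppose $C'$ has a singular point other than its vertex. Near that point, the distance to $\mathbb R^j\times\{\text{vertex}\}$ has bounded Hessian on the regular part, and its gradient is a unit vector orthogonal to $\mathbb R^j$. Blowing up gives $j+1$ functions with parallel orthonormal gradients. By (L2), this contradicts maximality.

So the singular set is $\mathbb R^j\times\{\text{vertex}\}$, and $n-j\ge4$. The link of $C'$ is a closed connected manifold of constant curvature $1$. Hence the cone is $\mathbb R^n/\Gamma$ with $\Gamma\ne1$. Its entropy is $-\log|\Gamma|\le-\log2$, a contradiction. ∎

**Theorem 4.** *A neck flow $\mathcal X$ with dominant linear mode is the Bryant soliton.*

Shift time so that $T>0$, and let $(M_i,g_i)$ be smooth flows converging to $\mathcal X$. Their initial times tend to $-\infty$, so $R\ge-o(1)$ on compact time intervals.

By (BL1) and Proposition 1, $g-g_B=O(e^{-3\rho/4})$. Fix $A$ so large that on $\{\rho\ge A-3\}$ the metric $g$ is close to $g_B$, with $\mathrm{Rm}>0$ and $R\asymp\rho^{-1}$. For large $i$, any compact part of this region embeds in the spacetime of $M_i$, preserving time and worldlines, and there $g_i\to g$ smoothly. Let $\Sigma_t=\{\rho(\cdot,t)=A\}\subset M_i$.

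**Lemma 5.** *There is $C$ such that the following holds for every $t_0<0$, all $i\ge i(t_0)$ and all $t\in[t_0,0]$. The sphere $\Sigma_t$ separates $M_i$, its inner side $K_t$ is compact, $\mathrm{Vol}(K_t)\le C$, and $R\ge C^{-1}$ on $K_t$.*

*Proof.* First assume that $\Sigma_t$ separates. Let $K_t$ be its closed inner side, and put $\delta_s=d_s(\cdot,K_s)$. For $p\in\Sigma_t$ we have $\rho(p,t-\tau)-A\asymp\tau$. So, by (H2), for bounded $\tau$ and large $i$,
$$\delta_{t-\tau}(p)\asymp\tau,\qquad\int d_{t-\tau}(p,\cdot)\,d\nu_{p,t;t-\tau}\le C\sqrt{1+\tau},\tag{11}$$
with constants independent of $t$ and $\tau$. Choose $c_1>0$ with $R\ge3c_1$ on the spheres $\Sigma_t$.

*Claim.* For each $D$ and all large $i$, we have $R(x,s)\ge c_1$ whenever $x\in K_s$ and $d_s(x,\Sigma_s)\le D$.

Let $\theta$ solve the heat equation with data $\min(1,\delta_{s-\tau})$ at time $s-\tau$. By (11) and (H1), $\theta(x,s)\ge\frac12$ if $\tau=\tau(D)$ is large. The maximum principle for bounded functions on $\bigcup_{t'}K_{t'}\times\{t'\}$ gives $R+o(1)\ge3c_1\theta$. This proves the claim.

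Now set $s=t-10n/c_1$, and write $\nu_x=\nu_{x,t;s}$. By (H1),
$$\nu_x\{R\ge c_1\}\le\tfrac1{10}.$$
Consider the heat solution with data $\min(1,\delta_s/D_1)$. By (11), it is at most $\frac1{10}$ on $\Sigma_{t'}$ for $s\le t'\le t$, if $D_1$ is large. The maximum principle gives
$$\nu_x\{\delta_s\ge D_1\}\le\tfrac1{10}\qquad(x\in K_t).$$

Let $B=\{0<\delta_s<D_1\}$, a bounded annulus in the embedded region, and put $\pi(x)=\nu_x(B)$. Suppose that $x\in\Sigma_t$, or that $x\in K_t$ and $\pi(x)\ge\frac14$. By (11) or (H1), respectively, all but $\frac1{10}$ of $\nu_x$ lies within a fixed distance of $\Sigma_s$. The claim then gives $\nu_x(K_s)\le\frac2{10}$, so $\pi(x)\ge\frac7{10}$. Since $K_t$ is connected, $\pi\ge\frac7{10}$ on all of $K_t$.

The function $\pi$ is a heat solution with compactly supported data. It tends to zero at infinity, and $\int\pi\,dg_t\le2\,\mathrm{Vol}(B)$. So $K_t$ is compact with bounded volume. Moreover,
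$$R(x,t)\ge\int R\,d\nu_x\ge\tfrac7{10}\inf_BR-o(1)\qquad(x\in K_t).$$

If $\Sigma_t$ does not separate, apply the same argument to a lift in the infinite cyclic cover dual to $\Sigma_t$. Both sides of the lift are noncompact, which is a contradiction. ∎

*Proof of Theorem 4.*

**Step 1: attaching an exact end.** Fix a large integer $L$ and a compact time interval, and take $i$ large. Attach the whole Bryant end to $K_t$. Use the metric $g_i$ on $K_t\cup\{\rho\le L\}$, use $g_B$ on $\{\rho\ge L+1\}$, and interpolate with a cutoff in between.

Let $Y$ equal $\nabla^{g_B}\rho$ on $\{\rho\ge A-1\}$, cut off to zero inside $\{\rho=A-2\}$. On the end, the flow of $\partial_t+Y$ preserves $\rho$ and $g_B$. Pulling back by this flow gives metrics on a fixed manifold $N=K\cup\{\rho>A\}$ with
$$\partial_tg=-2\mathrm{Ric}+\mathcal L_Yg+\mathsf e .$$
Here $\mathsf e$ is supported in $\{L\le\rho\le L+1\}$ and $|\mathsf e|\le Ce^{-3L/4}$. On the end, $R\asymp\rho^{-1}$ and $|\nabla^m(g-g_B)|\le C_me^{-3\rho/4}$ for $m\le L$. These constants do not depend on $L$, $i$ or $t$.

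**Step 2: an almost monotone quantity.** Let $\mathcal H=-4\Delta+R+1$. Put $u_0=\chi e^{\rho/2}$, with $\chi$ a fixed cutoff to the end. Since $\mathcal H e^{\rho/2}=0$ on the Bryant soliton, $\mathcal Hu_0$ is compactly supported and is $O(e^{-\rho/4})$.

Solve $\mathcal Hu=0$ with $u-u_0\in H^1$. The solution depends smoothly on $t$. The maximum principle gives $u>0$ and $|u-u_0|\le C$. On the end, $\mathcal He^{-\rho/4}\ge\frac12e^{-\rho/4}$, so $|u-u_0|\le Ce^{-\rho/4}$ there. Hence $f=2\log u$ satisfies assumptions 1–3 of Section 4 uniformly, after moving a fixed annulus into the compact part.

Define
$$\mathcal F(t)=\min_{\phi\in H^1}\int\big(u_0\mathcal Hu_0+2\phi\,\mathcal Hu_0+4|\nabla\phi|^2+(R+1)\phi^2\big)dg=\int u\,\mathcal Hu_0\,dg .$$
Then $|\mathcal F|\le C(L)$, independently of $i$ and of the time interval. Since $\partial_tg$ has compact support, Perelman's first variation formula and $\mathcal Hu=0$ give
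$$\mathcal F'=-\int\langle\partial_tg,h\rangle e^f,\qquad\partial_tg=-2h+\mathcal L_{Y-\nabla f}\,g+\mathsf e .$$
We have $\operatorname{div}(e^fh)=\frac12e^f\nabla(R-2\Delta f-|\nabla f|^2)=0$. Both $h$ and $Y-\nabla f$ are $O(e^{-3\rho/4})$, so the Lie derivative term integrates to zero. Therefore
$$\mathcal F'\ge\int|h|^2e^f-\int|\mathsf e|^2e^f\ge\int|h|^2e^f-Ce^{-L/4}.$$

Take the time interval to be $[-L-\ell,-L]$, with an integer $\ell\ge C(L)e^{L/4}$. By the pigeonhole principle, there are an integer $t_L\le-L$ and an infinite set $I_L$ of indices such that
$$\int_{t_L-1}^{t_L}\int_N|h|^2e^f\le Ce^{-L/4}\qquad(i\in I_L).\tag{12}$$

**Step 3: the early limit is the Bryant soliton.** Let $L_j\to\infty$, and let $i_j\in I_{L_j}$ be sufficiently large. Shift $M_{i_j}$ in time by $-t_{L_j}$, and base it at a point of $\Sigma_{t_{L_j}}$. By (L1), a subsequence converges to an ancient limit flow $\mathcal X'$ with $\mathcal N_\infty>-\log2$. Its regular part $\mathcal R'$ contains the smooth limit of the ends.

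By (12), after passing to a subsequence, assumption 4 holds for almost every $t\in(-1,0)$. For these $t$, Proposition 2 shows that an open subset of $\mathcal R'_t$ is isometric to an open subset of the Bryant soliton.

The slice $\mathcal R'_t$ is connected and real-analytic [Ko], and the Bryant soliton is complete and real-analytic. So the local isometry continues along every path [KN, Theorem VI.6.3]. Thus $|\mathrm{Rm}|\le C$ on $\mathcal R'_t$ for almost every $t\in(-1,0)$, and hence for all these $t$.

By Lemma 3, $\mathcal R'_t$ is complete. For almost every $t$ it is therefore a smooth quotient of the Bryant soliton. Every isometry fixes the tip, so the quotient is trivial. Hence $\mathcal X'$ is the Bryant soliton on $(-1,0)$, and the caps $K_t$ converge smoothly to compact subsets of it.

**Step 4: flowing forward.** By Step 3, for all large $L$ and all large $i\in I_L$, the caps $K_t$ with $t\in[t_L-\frac34,t_L-\frac12]$ have $\mathrm{Rm}>0$, bounded curvature and bounded diameter. Let $i\to\infty$. It follows that $\mathcal X_{t_L-1/2}$ is smooth and complete, with bounded nonnegative curvature operator.

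By (L3), $\mathcal X$ continues as a smooth flow, and $\mathrm{Rm}\ge0$ is preserved. This flow cannot become singular at a time $t^*<T$. Indeed, the region $\{\rho(\cdot,t^*)>A\}$ has bounded geometry up to time $t^*$. Its complement is compact, and distances decrease. So Perelman's estimate of bounded curvature at bounded distance [P, Corollary 11.6] bounds the curvature there as well.

Since $t_L\to-\infty$, the whole flow is smooth with $\mathrm{Rm}\ge0$. By (BL1), it is the Bryant soliton. ∎

## 6. The dominant quadratic mode

Put $r(q)=\big(\frac{n-1}{2R(q)}\big)^{1/2}$. Call $q\in\mathcal R_t$ an *$\varepsilon$-neck point* if it is the center of an $\varepsilon$-neck at scale $r(q)$. For such a point set $t_0=t+r(q)^2$.

In a neck flow, very early $H_n$-centers of $q$ are centers of arbitrarily precise necks. So (BL3) applies on $(-\infty,t]$. If $\varepsilon$ is small and the flow is not the cylinder, we can use the following description from [BL, Propositions 6.49 and 6.1(d)], together with the formula for $Q_2$ in [BL, §3].

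Let $\tau=-\log(t_0-s)\le\tilde\tau:=-2\log r(q)$. There are charts, smooth in time, in which $q(s)$ lies in $\{|x|<1\}$ and
$$e^\tau g_s=dx^2+g_S+U+O(\|U\|^{11})\quad\text{in }C^{10}\big(\{x^2<-10\log\|U\|\}\big).$$
The tensor $U(\tau)$ lies in a fixed finite-dimensional space of rotationally symmetric tensors with polynomial coefficients:
$$U=D\,dx^2+\Big(a+b\frac{x}{\sqrt2}+c\,\frac{x^2-2}{2\sqrt2}\Big)g_S+U^- .$$
It has these properties.

* $\|U\|\le C(|a|+|b|+|c|)\le C(\tilde\tau-\tau+10)^{-1}$. Also $\|U\|\le\eta$, where $\eta\to0$ as $\varepsilon\to0$.
* $U^-=O(\|U\|^2)$, and the $g_S$-component of $U^-$ is $O(\|U\|^3)$.
* $c'=-\sqrt2c^2+O(\|U\|^3)$.
* For some $T_3\in[-\infty,\tilde\tau]$, we have $c\le0$ on $(-\infty,T_3]$ and $\|U(\tau)\|\le Ce^{0.49(\tau-\tilde\tau)}\|U(\tilde\tau)\|$ on $(T_3,\tilde\tau]$.

**Lemma 6.** *If $\varepsilon$ is small, then $\mathrm{Rm}\ge0$ at every $\varepsilon$-neck point of a neck flow.*

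*Proof.* We may assume that the flow is not the cylinder. Integrating $c'\le C\|U\|^3$ from $T_3$ gives $c\le C\|U\|^3$ at $\tau=\tilde\tau$.

At this time, the rescaled scalar curvature at $q$ is exactly $\frac{n-1}2$, by the choice of $r(q)$. It also equals $\frac{n-1}2(1-a)+O(|b|+|c|+\|U\|^2)$. Hence $\|U\|\le C(|b|+|c|)$.

Write $dx^2+g_S+U=H\,dx^2+\Phi g_S$. The curvature operator of this metric has two eigenvalues. The spherical one is close to $\frac1{2(n-2)}$. The radial one is
$$\frac1H\Big(-\frac{\Phi''}{2\Phi}+\frac{\Phi'^2}{4\Phi^2}+\frac{\Phi'H'}{4\Phi H}\Big)=-(1+O(\eta))\frac c{2\sqrt2}+\frac{b^2}8+O(\|U\|^3).$$
Since $c\le C\|U\|^3$, this is at least $\frac18(|c|+b^2)-C\|U\|^3\ge C^{-1}\|U\|^2$. It therefore dominates the error $O(\|U\|^{11})$. ∎

Fix $\varepsilon$ small enough for Lemma 6, for (BL3)–(BL4), and for [BL, Proposition 8.1].

**Lemma 7.** *Suppose $\mathsf Q(\mathcal X)\ne0$. If $q_j$ are $\varepsilon$-neck points at times $t_j\to-\infty$, then $r(q_j)\to\infty$.*

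*Proof.* Suppose that $r(q_j)$ is bounded along a subsequence. Put $t_{0,j}=t_j+r(q_j)^2$. The times $\tilde\tau_j$ are bounded below. By [BL, Propositions 8.1, 8.16 and equations (8.7), (8.14)], the modes in the chart of $q_j$ satisfy
$$c=-\frac{1+o(1)}{\sqrt2\,|\tau|},\qquad D=O(|\tau|^{-1}),\qquad a,\ b,\ U^-=O(\tau^{-2})$$
as $\tau\to-\infty$, uniformly in $j$. So, on bounded ranges of $x$, the rescaled scalar curvature satisfies
$$\partial_xR=\frac{(n-1)x+o(1)}{4|\tau|}.$$
Consequently, for each $\Lambda$ there is $\tau_*(\Lambda)$ such that, for all $j$ and all $\tau\le\tau_*(\Lambda)$,

$(*)$ $R$ has a critical point in $\{|x|<1\}$, and none in $\{1\le|x|\le\Lambda\}$.

Fix a large $\Lambda=\Lambda(n)$ and a very negative $\tau_*\le\tau_*(\Lambda)$. Put $s_j=t_{0,j}-e^{-\tau_*}$. For $s\le s_j$, let $Z_j(s)$ be the slab $\{|x|\le1\}$ in the chart of $q_j$. Take $j$ large, and let
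$$J=\{s\le s_j:\ Z_j(s)\cap Z_1(s)\ne\emptyset\}.$$

The set $J$ is closed. It is also open in $(-\infty,s_j]$. Indeed, if the slabs meet, comparing $R$ at a common point shows that their scales nearly agree. So $Z_j(s)$ lies in the region $\{|x|\le\Lambda\}$ of the chart of $q_1$. By $(*)$, a critical point in the interior of $Z_j(s)$ lies in the interior of $Z_1(s)$. Thus the interiors meet, and this persists for nearby times.

The set $J$ is nonempty. By (H1) and (H2), $d_s(q_j(s),q_1(s))=O(\sqrt{-s})$ as $s\to-\infty$. So the same argument applies for very negative $s$, using $(*)$ for $q_1$ with a larger $\Lambda$.

Hence $s_j\in J$. But $R\approx\frac{n-1}2e^{\tau_*}$ on $Z_j(s_j)$, whereas $R\to0$ on $Z_1(s_j)$ as $j\to\infty$. This is a contradiction. ∎

*Proof of Theorem A.* By (BL2) and Theorem 4, we may assume $\mathsf Q(\mathcal X)\ne0$.

Let $q_j$ be $\varepsilon$-neck points at times $t_j\to-\infty$. Shift $t_j$ to $0$ and rescale $r(q_j)$ to $1$. By (L1), (BL3) and (BL4), a subsequence converges to a neck flow $\mathcal Y$ on $(-\infty,0)$. By (BL2) and Lemma 7,
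$$\mathsf Q(\mathcal Y)=\lim_j\ \mathsf Q(\mathcal X)/r(q_j)=0.$$
So $\mathcal Y$ is the cylinder or, by Theorem 4, the Bryant soliton. Its curvature stays bounded as $t\nearrow0$, because it does so along the limiting worldline. By (L3), the convergence is smooth at time $0$ too.

Call $x\in\mathcal R_t$ *$\eta$-modelled* if $R(x)>0$ and $(\mathcal R_t,R(x)g_t,x)$ is $\eta$-close to a cylinder or a Bryant soliton. The model may have any base point and is scaled to have $R=1$ there. These pointed models form a compact family. So for small $\eta$, every $\eta$-modelled point $x$ has two properties.

* It lies within distance $Cr(x)$ of an $\varepsilon$-neck point of comparable scale.
* It has $\mathrm{Rm}\ge0$. Either $x$ is an $\varepsilon$-neck point and Lemma 6 applies, or $x$ corresponds to a point in a fixed compact part of the Bryant soliton.

The first property, the convergence above and Lemma 7 give a time $t_1$ such that, for $t\le t_1$, every $\eta$-modelled point is $\frac\eta2$-modelled and has $R\le1$. The set of $\eta$-modelled points in $\mathcal X_t$ therefore contains a ball of fixed radius around each of its points. It is nonempty for very negative $t$, so it is then all of $\mathcal X_t$.

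Thus, at very negative times, $\mathcal X$ is a smooth flow with bounded nonnegative curvature operator. It is $\kappa$-noncollapsed by [BL, Lemma 6.38]. By [He, Theorem 1.3], which builds on [BN, BDNS], a $\kappa$-solution asymptotic to $\mathbb R\times S^{n-1}$ is the cylinder, the Bryant soliton or Perelman's oval. Since $\mathsf Q\ne0$, it is the oval.

By (L3), $\mathcal X$ agrees with the oval until extinction. It cannot continue further, since $\inf R$ is nondecreasing and tends to infinity at that time. ∎

## 7. Proof of Theorem B

We follow the scale selection of [CHHW]. Suppose $(M_i,g_i,x_i)$ are counterexamples with $\delta_i\to0$. Fix $\varepsilon$ as in (BL3)–(BL4). Let $r_i$ be the infimum of all $r$ such that, for every $s\in[r,1]$, every $H_n$-center of $(x_i,0)$ at time $-s^2$ is the center of an $\varepsilon$-neck at scale $s$.

Each flow has bounded curvature, so $r_i>0$. By (L3), near the given necks the flows converge to the shrinking cylinder on $[-1,0)$. The $H_n$-centers stay at bounded distance from these necks [B1, Corollary 9.6]. Hence $r_i\to0$.

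Let $p_i$ be an $H_n$-center of $(x_i,0)$ at time $-4r_i^2$. By (H1), its $H_n$-centers at time $-1$ lie at bounded distance from the given neck center. So (BL3) applies to the worldline of $p_i$.

Rescale $r_i$ to $1$. By (L1) and (BL4), the flows based at $(x_i,0)$ subconverge to a neck flow on $(-\infty,0)$. It is one of the models in Theorem A. There are three cases.

* The model is still smooth at time $0$. By (L3), the convergence is smooth at time $0$, and $x_i$ stays at bounded distance by [B1, Corollary 9.6]. So the conclusion holds for large $i$.
* The model is an oval that becomes extinct at time $0$. Then, for large $i$, $M_i$ is arbitrarily close to a round sphere at some time. It stays so up to scaling [Hu], and again the conclusion holds.
* The model is the cylinder that becomes extinct at time $0$. Then the condition defining $r_i$ holds with $r=r_i/2$ for large $i$.

Each case is a contradiction. ∎

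## 8. Proof of Theorem C

Fix $t$ and a Euclidean coordinate $z$ on $\mathbb R^{k-1}$. We work on the end $\{\rho\ge A\}$ given by (BL1), with $A$ large, and use Proposition 1. For large $L$, let $p_\pm$ be points with $z=\pm L$, $y=L^{1/4}$, and the other Euclidean coordinates zero.

**A lower bound for distance.** Put $s=t-L^{10}$ and
$$\zeta(z,t')=L^7e^{-(t'-s)/L^{14}}\sin(z/L^7).$$
This function solves the model heat equation, so $\Box_g\zeta=O(e^{-3\rho/4})$. Let $\chi$ be a cutoff that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Let $\theta$ solve the heat equation on $M$ with data $\chi(\rho/L^9)\zeta$ at time $s$. Then $|\theta|\le L^7$, and $|\nabla\theta|\le1+CL^{-4}$ because $\Box|\nabla\theta|^2\le0$.

By (1), the function
$$CL^7e^{-\rho/2}\big(1+e^{L^9/2-(t'-s)/5}\big)$$
is a barrier for $|\theta-\zeta|$ on the end. So $\theta(p_\pm,t)=\pm L+o(1)$, and
$$d_t(p_+,p_-)\ge2L-o(1).\tag{13}$$

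**An upper bound for distance.** Let $x$ lie in the end, with $y(x)=y_0$. Join $x$ to $p_\pm$ by a path, with parameter $\vartheta\ge0$, along which $z$ has unit speed and
$$y=4\log(e^{y_0/4}+\vartheta)+\epsilon\vartheta,\qquad0\le\epsilon\le2L^{-3/4}.$$
Let the remaining coordinates move at constant speed. The length of this path is at most
$$L\mp z(x)+C\int_0^\infty(e^{y_0/4}+\vartheta)^{-2}d\vartheta+o(1).$$
Together with (13), this shows that a subsequence of $d_t(\cdot,p_\pm)-L$ converges to functions $b_\pm$ with
$$b_++b_-\ge0\ \text{ on }M,\qquad b_\pm\le\mp z+Ce^{-y/4}\ \text{ on the end}.$$

**Splitting.** Since $\mathrm{Ric}\ge0$, both $b_\pm$ are superharmonic. By Laplacian comparison, a nonzero nonnegative superharmonic function is at least $c\,d(o,\cdot)^{2-n}$ outside a ball about a fixed point $o$. But $b_++b_-$ decays exponentially in $y$, so it vanishes identically.

As in the Cheeger–Gromoll theorem, $\nabla b_-$ is then a parallel unit field, and $b_-=z+O(e^{-y/4})$. Applying this to each coordinate shows that every time slice splits off $\mathbb R^{k-1}$.

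By uniqueness [CZ], the finite-dimensional space of functions with parallel gradient is nondecreasing in $t$. It is therefore constant for very negative $t$, and the flow is a product $\mathbb R^{k-1}\times M'$. The factor $M'$ is asymptotic to $\mathbb R\times S^{n-k}$. It has $\mathrm{Rm}\ge0$, by Theorem A if $\dim M'\ge4$ and by [Ch] if $\dim M'=3$. Now (BL1) applies. ∎
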